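# Cube-root fluctuations and the Baik–Rains tail for all attractive deposition processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the attractive nearest-neighbour particle systems with product stationary measures studied by Balázs, Komjáthy and Seppäläinen. They include zero-range, misanthrope and bricklayer processes with general monotone rates. At every density where the flux has nonzero curvature, we prove that the current across the characteristic fluctuates on scale $t^{1/3}$ and a second class particle on scale $t^{2/3}$. This was previously known under an additional "microscopic concavity" hypothesis, verified only for special rates. We also prove that the moderate deviations of the current are universal, with the exact Baik–Rains tail constant $2/3$. The proof uses Rains's generating function identity and a conditional form of the same exponential tilt.

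## 1. Introduction

### 1.1 The models

Let $I\subset\mathbb Z$ be a finite or infinite interval containing $0$ and $1$. Let $\mu$ be a log-concave probability measure with support $I$. In a configuration $\eta\in I^{\mathbb Z}$, a particle jumps from $x$ to $x+1$ at rate $p(\eta_x,\eta_{x+1})$, and from $x+1$ to $x$ at rate $q(\eta_{x+1},\eta_x)$. Jumps that would leave $I^{\mathbb Z}$ have rate zero. We assume the following for $r\in\{p,q\}$.

**(A1)** $r$ is nondecreasing in its first argument and nonincreasing in its second.

**(A2)** Whenever all arguments lie in $I$,
$$\mu(y+1)\mu(z)\,r(y+1,z)=\mu(z+1)\mu(y)\,r(z+1,y).$$
Also, $d=p-q$ satisfies $d(y,z)-d(z,y)=\gamma(y)-\gamma(z)$ for some function $\gamma$.

**(A3)** $r$ has all moments under $\mu\otimes\mu$.

Condition (A1) is attractiveness, and (A2) makes $\nu=\mu^{\otimes\mathbb Z}$ stationary. Every process in the class of [4, §2.1] satisfies these assumptions at every density. (The arguments of $q$ are written there in the opposite order.)

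For example, let $g$ be nondecreasing and of at most exponential growth, with $g(0)=0<g(1)$. The zero-range process has $p(y,z)=\mathsf p\,g(y)$, $q(y,z)=\mathsf q\,g(y)$ and $\mu(y)\propto\phi^y/(g(1)\cdots g(y))$, where $0<\phi<\sup g$.

For small $|\theta|$, put $\mu_\theta(y)\propto e^{\theta y}\mu(y)$. Write $\langle\cdot\rangle_\theta$ for expectation under $\mu_\theta^{\otimes\mathbb Z}$, omitting the subscript when $\theta=0$. Define
$$J_x=p(\eta_x,\eta_{x+1})-q(\eta_{x+1},\eta_x),\qquad j(\theta)=\langle J_0\rangle_\theta,\qquad \rho(\theta)=\langle\eta_0\rangle_\theta .$$
The flux $\mathcal H$ is defined by $\mathcal H(\rho(\theta))=j(\theta)$. Set
$$\rho=\rho(0),\qquad \chi=\operatorname{Var}_\mu(\eta_0),\qquad V=\mathcal H'(\rho),\qquad \kappa=\chi^2\mathcal H''(\rho).$$
Then $v(\theta)=j(\theta)-V\rho(\theta)$ satisfies
$$v(\theta)=v(0)+\tfrac12\kappa\theta^2+O(|\theta|^3).\tag{1}$$

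The height function satisfies $\eta_y=h_{y-1}-h_y$ and $h_0(0)=0$. A right jump across bond $x=(x,x+1)$ raises $h_x$ by one, and a left jump lowers it by one. For the process started from $\nu$, the centred current across the characteristic is
$$X_t=h_{\lfloor Vt\rfloor}(t)-\mathbb E h_{\lfloor Vt\rfloor}(t).$$

Finally, let
$$\sigma(y)=\mu(y)^{-1}\sum_{z>y}(z-\rho)\mu(z)\ \ge 0 .$$
As in [4, 6], give $\eta_0$ the law $\sigma\mu/\chi$ and the other sites the law $\mu$, independently. Run $\eta$ and $\eta+e_0$ in the basic coupling, where $e_y$ denotes one particle at $y$. The position $Q(t)$ of their single discrepancy is the *second class particle*.

### 1.2 Previous results

Following van Beijeren, Kutner and Spohn [18], one expects $X_t$ to be of order $t^{1/3}$ and $Q(t)-Vt$ to be of order $t^{2/3}$ whenever $\kappa\ne0$.

Balázs and Seppäläinen [7] proved this for ASEP, and Balázs and Komjáthy [3] for the constant-rate totally asymmetric zero-range process. The best general result is due to Balázs, Komjáthy and Seppäläinen [4]. They obtain the order of $\operatorname{Var}X_t$, and of $\mathbb E|Q(t)-Vt|^m$ for $1\le m<3$, under a coupling hypothesis called microscopic concavity. That hypothesis, or its convex analogue, was verified for:

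- ASEP;
- totally asymmetric zero-range processes with concave rates whose increments decay geometrically [4];
- the exponential bricklayer process [5].

The general case was left open, even for concave zero-range rates.

Quastel and Valkó proved diffusivity of order $t^{1/3}$, in the Laplace transform sense, for finite-range exclusion by comparison with a nearest-neighbour model [15]. For general lattice gases they obtained exponents between $1/4$ and $1/2$ [16]. Convergence to the Baik–Rains law [2] is known for integrable cases such as TASEP [9] and ASEP [1].

Rains [17] computed one exponential moment of a last passage time with two boundary parameters. He used it, with monotonicity in the parameters, to bound the unextended model, and heuristically to predict the scale of its fluctuations. Emrah, Janjigian and Seppäläinen [8] derived sharp moderate deviations for exponential last passage percolation from this identity. Landon and Sosoe derived tail bounds of order $e^{-cs^{3/2}}$ for integrable polymers and for the non-integrable diffusions of [12] in [13], and for ASEP in [14]. These arguments use a path structure or a microscopic convexity property.

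### 1.3 New results

We assume only (A1)–(A3). Constants may depend on $p,q,\mu$ and on the order of a moment.

**Theorem 1 (generating function).** There are $\lambda_0>0$ and $C<\infty$ such that, for $t\ge0$, $|\lambda|\le\lambda_0$ and $\tau=|\lambda|^3t$,
$$\log\mathbb Ee^{\lambda X_t}\le C(1+\tau).\tag{2}$$
If $\kappa\neq0$, then
$$\Big|\log\mathbb Ee^{\lambda X_t}-\tfrac16(\kappa\lambda^3)_+\,t\Big|\le C\big(1+\tau^{4/5}+|\lambda|\tau\big).\tag{3}$$

**Theorem 2 (exponents).** If $\kappa\ne0$, then for every $m>0$ and all large $t$,
$$\mathbb E|X_t|^m\asymp t^{m/3},\qquad \mathbb E|Q(t)-Vt|^m\asymp t^{2m/3}.$$
In particular $\operatorname{Var}X_t\asymp t^{2/3}$, and the diffusivity satisfies
$$D(t):=\frac1{\chi t}\sum_x(x-Vt)^2\operatorname{Cov}(\eta_x(t),\eta_0(0))\asymp t^{1/3}.$$
The upper bounds also hold when $\kappa=0$.

**Theorem 3 (universal tail).** Suppose $\kappa\neq0$, and let $\xi_t=\operatorname{sgn}(\kappa)X_t/(|\kappa|t/2)^{1/3}$. If $s\to\infty$ and $s/t^{2/3}\to0$, then
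$$\log\mathbb P(\xi_t>s)=-\big(\tfrac23+o(1)\big)s^{3/2}.$$
Moreover, $\mathbb P(\xi_t<-s)\le Ce^{-cs^{12/7}}$ for $1\le s\le t^{7/24}$.

Theorem 2 removes the microscopic concavity hypothesis from [4]. Neither the rates nor the flux need be globally convex or concave. For an asymmetric zero-range process with concave nonlinear $g$, such as $g(y)=\sqrt y$, it applies at every density, since then $\kappa\neq0$ [4, Appendix].

In Theorem 3, $2/3$ is the upper-tail constant of the Baik–Rains law, and $(|\kappa|/2)^{1/3}$ is the scale factor given by Rains's prescription. The exponent $12/7$ improves, in the stated range, the exponent $3/2$ obtained for ASEP in [14]. The expected optimal exponent is $3$. We do not prove convergence in distribution.

### 1.4 Method

The lower bound follows Rains: we compute one exponential moment in a two-parameter extension and compare by monotonicity.

For the upper bound we tilt by the exponential of a smoothed height and condition on the final configuration. Adding a particle at $y$ multiplies the resulting density by $e^{\lambda(\Psi_y-U_y)}$, where $\Psi$ and $U$ are monotone sequences in $[0,1]$. This factor has total variation $O(|\lambda|)$ in $y$ for *every* configuration. Integration by parts and Abel summation then bound the nonlinear part of the current by the maximum of a random walk. This takes the place of microscopic concavity.

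Integration by parts was used for the KPZ equation in [11]. Our comparison with squares of block sums is in the spirit of the second-order Boltzmann–Gibbs principle [10].

## 2. The two-parameter extension

### 2.1 Finite systems

We work on the sites $\Lambda=\{-N+1,\dots,N\}$, with heights $h_{-N},\dots,h_N$. Fix small parameters $a,b$. In the rates at bond $-N$, average the missing variable $\eta_{-N}$ against $\mu_a$. At bond $N$, average $\eta_{N+1}$ against $\mu_b$. The initial law $\nu_{a,b}$ is the product of $\mu_a$ on sites $y\le0$ and $\mu_b$ on sites $y\ge1$.

Write $\mathbb E_{a,b}$ for the expectation, and $\mathbb E=\mathbb E_{0,0}$. A star denotes the dynamics with $p$ and $q$ interchanged, which also satisfy (A1)–(A3). We always take $N$ large enough to contain the intervals under discussion. No constant depends on $N$.

Attach a unit Poisson process on $(0,\infty)^2$ to each bond and direction. At a point $(s,u)$, perform the jump if $u$ is at most its current rate. Using the same points for different initial states gives the basic coupling.

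If $h\le h'$ and $h_x=h'_x$, then $\eta_x\le\eta'_x$ and $\eta_{x+1}\ge\eta'_{x+1}$. Hence (A1) gives:

**(M)** The evolution preserves the order of height functions and commutes with adding an integer constant.

At a maximum of $h$ we have $\eta_x\le0\le\eta_{x+1}$, so the upward rate there is bounded by a constant. The same holds for downward rates at a minimum, and at the boundary bonds. Thus $\sup_{s\le t}\|h(s)\|_\infty$ is at most $\|h(0)\|_\infty$ plus a Poisson variable. In particular there is no explosion. Since $\mu$ has exponential tails, this supremum has finite exponential moments in a range independent of $N$ and $t$. Together with (A3) and stationarity, this justifies our uses of Dynkin's formula.

### 2.2 Rains's identity

**Lemma 4.** For small $a,b$,
$$\mathbb E_{a,b}\,e^{(b-a)h_x(t)}=\exp\int_a^b\big(tj(\theta)-x\rho(\theta)\big)\,d\theta.\tag{4}$$
For $a=b=0$, the process $\eta(\cdot)$ is stationary, and its time reversal is the starred process.

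*Proof.* Let $c(\eta,\eta')$ be the rate of a jump, and $\Delta h_0$ the resulting change of $h_0$. The first part of (A2) gives
$$\nu_{a,b}(\eta)\,c(\eta,\eta')\,e^{(b-a)\Delta h_0}=\nu_{a,b}(\eta')\,c^*(\eta',\eta).\tag{5}$$
At a boundary bond, this follows by summing (A2) over the missing variable.

Let $T,T^*$ be the total jump rates. By the second part of (A2), their difference telescopes:
$$T^*(\eta)-T(\eta)=\langle\gamma\rangle_b-\langle\gamma\rangle_a .$$
If $y\sim\mu_a$ and $z\sim\mu_b$ are independent, then (A2) also gives
$$\langle\gamma\rangle_b-\langle\gamma\rangle_a=E[d(z,y)-d(y,z)]=(e^{b-a}-1)\,E\,d(y,z).$$
Letting $b\to a$ shows that $\frac{d}{d\theta}\langle\gamma\rangle_\theta=j(\theta)$. Hence $T^*-T=\int_a^bj$.

Multiply (5) along a path and include the holding-time factors. The probability density of the path, times $e^{(b-a)h_0(t)}$, equals $\exp(t\int_a^bj)$ times the density of the reversed path for the starred process started from $\nu_{a,b}$. Neither process explodes, so for $F\ge0$,
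$$\mathbb E_{a,b}\big[e^{(b-a)h_0(t)}F(\eta(t))\big]=e^{t\int_a^bj}\int F\,d\nu_{a,b}.$$
Taking $F=e^{(b-a)(h_x-h_0)}$ gives (4). Taking $a=b=0$ in the path identity gives the last assertion. ∎

We will use time reversal in the following form. Let $h$ be any height function of $\eta$.

**(R)** Given $\eta(s)=\eta$, the vector $h(s)$ has the law of $h-h_0^*(s)$, where $h^*$ is the starred process started from $h$.

**Corollary 5.** For small $|\lambda|$,
$$\log\mathbb Ee^{\lambda X_t}\ge\tfrac16(\kappa\lambda^3)_+t-C(\lambda^4t+\lambda^2).$$

*Proof.* Let $h'$ be the process with parameters $(0,\lambda)$. If $\lambda>0$, then $\mu_\lambda$ stochastically dominates $\mu$, so we can couple the initial states with $h'(0)\le h(0)$. The change of right boundary parameter lowers the upward rate at bond $N$ and raises the downward rate. Hence $h'(t)\le h(t)$. For $\lambda<0$ the inequalities are reversed. In both cases $\lambda h'(t)\le\lambda h(t)$.

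Take $x=\lfloor Vt\rfloor$. Since $\mathbb Eh_x(t)=tj(0)-x\rho$, identity (4) gives
$$\log\mathbb Ee^{\lambda X_t}\ge\int_0^\lambda\Big[t\big(v(\theta)-v(0)\big)+(Vt-x)\big(\rho(\theta)-\rho\big)\Big]d\theta .$$
Use (1) if $\kappa\lambda>0$. Otherwise use Jensen's inequality, $\mathbb Ee^{\lambda X_t}\ge1$. ∎

### 2.3 Infinite volume

Couple the stationary systems of all sizes through the same initial variables and Poisson points, and fix $t$. Call a configuration bad if some rate exceeds $\sqrt N$. A system that visits a bad configuration before time $t$ either jumps from one or is bad at time $t$. This has probability at most
$$\nu(\mathrm{bad})+t\langle T\mathbf 1_{\mathrm{bad}}\rangle,$$
which decays faster than any power of $N$ by (A3).

Suppose neither the system of size $N$ nor that of size $N+1$ becomes bad. A disagreement can then reach $[-N/2,N/2]$ only through a time-ordered chain of Poisson points, with marks at most $\sqrt N$, on $n=\lfloor N/2\rfloor$ consecutive bonds. This has probability at most $2(2t\sqrt N)^n/n!$.

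By Borel–Cantelli, the heights in each bounded space-time region are almost surely independent of $N$ for large $N$. The limit is the stationary process on $\mathbb Z$. The same comparison applies to shifted boxes, and to any $\nu$-stationary process on $\mathbb Z$ that obeys the Poisson rules. So the limit is unique, and it is a translation-covariant function of i.i.d. inputs.

Both initial laws in the definition of $Q$ are absolutely continuous with respect to $\nu$. The convergence therefore applies to the second class particle too.

## 3. Static estimates

A *local function* will mean a function $g$ of finitely many sites that has all moments under $\nu$. Its translate by $x$ is $g_x$. For an interval $B$, put
$$M_B(g)=\max_{z\in B}\Big|\sum_{y\in B,\,y\le z}g_y\Big| .$$
If $\langle g\rangle=0$, split the sum into finitely many sums of i.i.d. terms. The Doob and Marcinkiewicz–Zygmund inequalities give
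$$\|M_B(g)\|_{L^m(\nu)}\le C|B|^{1/2}.\tag{6}$$

### 3.1 Integration by parts

Call a site $y$ *admissible* for $\eta$ if $\eta_y+1\in I$. At such a site, set $D_yF(\eta)=F(\eta+e_y)-F(\eta)$.

**Lemma 6.** Let $g$ be a local function of the sites in $A$. There are local functions $g^i$, $i\in A$, of the same sites, with $g^i=0$ when $i$ is not admissible, such that
$$\langle(g-\langle g\rangle)F\rangle=\sum_{i\in A}\langle g^iD_iF\rangle\qquad\text{for all }F\in L^2(\nu).$$

*Proof.* First let $g$ be a centred function of one site. Use the usual Stein kernel
$$\hat g(y)=\frac1{\mu(y)}\sum_{z>y}g(z)\mu(z)=-\frac1{\mu(y)}\sum_{z\le y}g(z)\mu(z).$$
Log-concavity gives $\sum_{z>y}\mu(z)\le C\mu(y)$ for $y\ge0$, and $\sum_{z\le y}\mu(z)\le C\mu(y)$ for $y<0$. By Hölder's inequality and exchange of sums,
$$\langle|\hat g|^m\rangle\le C^{m-1}\langle|\eta_0||g|^m\rangle<\infty\qquad(m\ge1).$$
We have $\mu(y-1)\hat g(y-1)=\mu(y)(g+\hat g)(y)$. Summation by parts now gives the claim, and this relation also shows that the sums converge absolutely.

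In general, reveal the sites of $A$ one at a time and write $g-\langle g\rangle$ as a sum of martingale differences. Apply the one-site result to each difference in its last revealed variable, with the other variables fixed. ∎

Define $\mathcal Tg=\sum_i(g^i)_{-i}$. Summing Lemma 6 over an interval $B$ and reindexing gives
$$\sum_{x\in B}\langle(g_x-\langle g\rangle)F\rangle=\sum_{y\in B}\langle(\mathcal Tg)_yD_yF\rangle+\text{end terms}.\tag{7}$$
There are boundedly many end terms. Each has the form $\pm\langle g^i_xD_{x+i}F\rangle$ with $x$ near an endpoint of $B$.

Taking $F=\prod_{i\in A}\mu_\theta(\eta_i)/\mu(\eta_i)$ in Lemma 6 gives
$$\langle g\rangle_\theta-\langle g\rangle=(e^\theta-1)\langle\mathcal Tg\rangle_\theta .\tag{8}$$
Now put
$$w=J_0-V\eta_0-v(0),\qquad W=\mathcal Tw,\qquad W'=\mathcal TW .$$
These depend on the sites $\{0,1\}$, $\{-1,0,1\}$ and $\{-2,\dots,2\}$ respectively. Applying (8) twice and using (1), we get
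$$\langle w\rangle=\langle W\rangle=0,\qquad\langle W'\rangle=\kappa/2.\tag{9}$$

### 3.2 The current under a tilted measure

Let $0<|\lambda|\le\lambda_0$, with $\lambda_0$ small. Let $f>0$ be a probability density with respect to $\nu$ on $I^\Lambda$, and write $\langle G\rangle_f=\langle Gf\rangle$. In this subsection we assume:

**(L)** $|\log f(\eta)-\log f(\eta')|\le2|\lambda|\,\|h-h'\|_\infty$ for all height functions $h,h'$ of $\eta,\eta'$.

**(G)** There are functions $\beta_y(\eta)$ with $D_yf=\beta_yf$ at admissible sites, such that for every $\eta$,
$$\max_y|\beta_y|\le2|\lambda|,\qquad\sum_y|\beta_{y+1}-\beta_y|\le4|\lambda| .$$

By (L), $f\in L^4(\nu)$. So Lemma 6 applies to $f$ times any local function.

**Lemma 7.** Let $g$ be a fixed local function of the sites $\{-2,\dots,2\}$. Then $\langle g_x^2\rangle_f\le C$. If $\langle g\rangle=0$ and $|B|\ge\lambda^{-2}$, then
$$\langle M_B(g)^2\rangle_f^{1/2}\le C|\lambda||B|.$$

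*Proof.* Let $B'$ be an interval of at most $3\lambda^{-2}$ sites. Let $f'$ be the marginal density on $B'$, and let $M=M_{B'}(\eta_0-\rho)$.

If $\eta$ and $\eta'$ agree outside $B'$, choose their heights to agree to the left of $B'$. Then $\|h-h'\|_\infty\le M(\eta)+M(\eta')$. By (L),
$$f'(\eta)\,e^{-2|\lambda|M(\eta')}\le e^{2|\lambda|M(\eta)}f'(\eta').$$
Integrating over $\eta'$ and using Jensen's inequality gives $f'\le e^{2|\lambda|(M+\langle M\rangle)}$. Doob's inequality gives $\langle e^{4|\lambda|M}\rangle\le Ce^{C\lambda^2|B'|}\le C$. Hence $\|f'\|_{L^2(\nu)}\le C$, and
$$\langle G^2\rangle_f\le C\langle G^4\rangle^{1/2}$$
for every function $G$ of the sites in $B'$.

This proves the first claim. For the second, cut $B$ into at most $2\lambda^2|B|$ intervals of length at most $\lceil\lambda^{-2}\rceil$. By (6), each contributes at most $C/|\lambda|$ to the norm. ∎

**Proposition 8.** Let $K$ be an interval of $R\ge\lambda^{-2}$ sites. Then
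$$\Big|\frac\lambda R\sum_{x\in K}\langle w_x\rangle_f\Big|\le C|\lambda|^3.\tag{10}$$
If $\kappa\ne0$ and $R=n\ell$, with integers $n\ge1$ and $\ell\ge\lambda^{-2}$, then
$$\frac\lambda R\sum_{x\in K}\langle w_x\rangle_f\le\frac{(\kappa\lambda)_+}{2R}\sum_{y\in K}\langle\beta_y^2\rangle_f+C|\lambda|^3\Big(\frac1{\sqrt n}+\frac1{\lambda^2\ell}+|\lambda|\Big).\tag{11}$$

*Proof.* By (7), (G) and Lemma 7,
$$\sum_{x\in K}\langle w_x\rangle_f=\Big\langle\sum_{y\in K}\beta_yW_y\Big\rangle_f+O(|\lambda|).\tag{12}$$
Abel summation and (G) give the pointwise bound $|\sum_K\beta_yW_y|\le6|\lambda|M_K(W)$. Since $\langle W\rangle=0$, Lemma 7 proves (10).

*Reduction to blocks.* Divide $K$ into $n$ blocks $B$ of length $\ell$. Put
$$S_B=\sum_{y\in B}W_y,\qquad\bar\beta_B=\frac1\ell\sum_{y\in B}\beta_y .$$
By Abel summation, $|\sum_B(\beta_y-\bar\beta_B)W_y|$ is at most $2M_B(W)$ times the variation of $\beta$ within $B$. These variations sum to at most $4|\lambda|$. Also,
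$$\langle\max_BM_B(W)\rangle_f\le\Big(\sum_B\langle M_B(W)^2\rangle_f\Big)^{1/2}\le C|\lambda|\ell\sqrt n .$$
Thus (12) becomes
$$\sum_{x\in K}\langle w_x\rangle_f=\sum_B\langle\bar\beta_BS_B\rangle_f+O(\lambda^2\ell\sqrt n).\tag{13}$$

*A second integration by parts.* Fix a block and write $S=S_B$. Let $S^{(y)}$ be $S$ with the terms $W_z$, $|z-y|\le2$, removed. It does not depend on the sites $y-1,y,y+1$. Lemma 6 with $F=fS^{(y)}$ therefore gives
$$\langle W_yS^{(y)}\rangle_f=\sum_{i=-1}^1\langle\beta_{y+i}W^i_yS^{(y)}\rangle_f .$$
By Lemma 7, replacing $S^{(y)}$ by $S$ changes each side by $O(1)$. Sum over $y\in B$ and reindex. The end terms are $O(|\lambda|\langle S^2\rangle_f^{1/2})=O(\lambda^2\ell)$, so
$$\langle S^2\rangle_f=\Big\langle S\sum_{y\in B}\beta_yW'_y\Big\rangle_f+O(\ell).$$

Let $Y=\kappa\ell\bar\beta_B/2$. Abel summation gives
$$\Big|\sum_{y\in B}\beta_yW'_y-Y\Big|\le6|\lambda|M_B(W'-\kappa/2).$$
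By (9), Lemma 7 and Cauchy–Schwarz,
$$\langle S^2\rangle_f=\langle YS\rangle_f+O(\mathcal E),\qquad \mathcal E=\ell+|\lambda|^3\ell^2 .$$
Since $S^2\ge0$ and $2YS-S^2\le Y^2$, it follows that
$$-C\mathcal E\le\langle YS\rangle_f\le\langle Y^2\rangle_f+C\mathcal E .$$

Multiply by $2\lambda/(\kappa\ell)$. Use the upper bound when $\kappa\lambda>0$ and the lower bound when $\kappa\lambda<0$. In both cases,
$$\lambda\langle\bar\beta_BS_B\rangle_f\le\tfrac12(\kappa\lambda)_+\,\ell\,\langle\bar\beta_B^2\rangle_f+C(|\lambda|+\lambda^4\ell).$$
Finally, $\ell\bar\beta_B^2\le\sum_B\beta_y^2$. Summing over the blocks and using (13) proves (11). ∎

## 4. Proof of Theorem 1

We work in the finite stationary system, with $t>0$ and $\lambda\neq0$.

**Step 1: a smoothed height.** For an integer $R\ge1$, define
$$\Psi_y(s)=\min\Big\{1,\frac{(y-Vs)_+}R\Big\},\qquad\psi_x=\Psi_{x+1}-\Psi_x,\qquad A_s(h)=\sum_x\psi_x(s)h_x .$$
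The weights satisfy $0\le\psi_x\le1/R$ and $\sum_x\psi_x=1$. Write $z=\lfloor Vs\rfloor$ and $K_s=\{z+1,\dots,z+R\}$. Summation by parts gives
$$A_s(h)=h_z-\sum_{y\in K_s}(1-\Psi_y)\eta_y.\tag{14}$$
For almost every $s$, we have $\partial_sA_s(h)=-\frac VR\sum_{K_s}\eta_y$. The jumps contribute $\sum_x\psi_xJ_x$ to the drift. So the drift of $A_s:=A_s(h(s))$ is
$$v(0)+\frac1R\sum_{x\in K_s}w_x+\psi_z\,(J_z-J_{z+R}).\tag{15}$$

**Step 2: the tilted density.** Let $f_s$ be the density of $\eta(s)$ after tilting the process by $e^{\lambda A_s}$. By (R),
$$f_s(\eta)\propto e^{\lambda(A_s(h)-\Phi(h))},\qquad\Phi(h)=-\lambda^{-1}\log\mathbb E^*_h\,e^{-\lambda h^*_0(s)} .$$
By (M), $\Phi$ is nondecreasing and $\Phi(h+1)=\Phi(h)+1$, for either sign of $\lambda$. Thus $\Phi$, like $A_s$, is 1-Lipschitz in the supremum norm. This proves (L).

Adding a particle at $y$ replaces $h$ by $h+\mathbf 1_{\{\cdot<y\}}$, which increases $A_s(h)$ by $\Psi_y$. At admissible sites, put
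$$U_y=\Phi(h+\mathbf 1_{\{\cdot<y\}})-\Phi(h).$$
The indicators lie between $0$ and $1$ and increase with $y$. Hence $U_y\in[0,1]$, and $U_y$ is nondecreasing in $y$. Extend $U$ to the remaining sites so that both properties persist. Then (G) holds with
$$\beta_y=e^{\lambda(\Psi_y-U_y)}-1.$$

The function $\sum_{K_s}(\Psi_y-U_y)^2$ is convex in $U$. Its maximum over nondecreasing sequences in $[0,1]$ is therefore attained at a sequence of $l$ zeros followed by $R-l$ ones. Its value there is at most
$$R^{-2}\Big(\sum_{i=1}^li^2+\sum_{i=1}^{R-l}i^2\Big)\le\frac R3+1 .$$
Consequently, for $R\ge\lambda^{-2}$,
$$\frac1R\sum_{y\in K_s}\beta_y^2\le\frac{\lambda^2}3+C|\lambda|^3.\tag{16}$$

**Step 3: the differential inequality.** Let $R\ge\lambda^{-2}$ and $Z(s)=\mathbb Ee^{\lambda(A_s-\mathbb EA_s)}$. Apply Dynkin's formula, expanding $e^{\pm\lambda\psi_x}-1=\pm\lambda\psi_x+O(\lambda^2\psi_x^2)$.

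The rates have bounded expectations under $f_s$ by Lemma 7, and $\sum_x\psi_x^2\le1/R$. Lemmas 6 and 7 with (G) give $\langle J_x\rangle_{f_s}=j(0)+O(|\lambda|)$. Hence (15) yields, for almost every $s$,
$$\frac d{ds}\log Z(s)=\frac\lambda R\sum_{x\in K_s}\langle w_x\rangle_{f_s}+O(\lambda^2/R).\tag{17}$$

By (14) and stationarity, $X_s-(A_s-\mathbb EA_s)$ is a sum of $R$ independent centred occupation variables with coefficients in $[0,1]$. So, for all sufficiently small $|\theta|$,
$$\log\mathbb E\,e^{\theta(X_s-A_s+\mathbb EA_s)}\le C\theta^2R.\tag{18}$$
Since $X_0=0$, this also gives $\log Z(0)\le C\lambda^2R$.

Choose $R=\lceil\lambda^{-2}\rceil$. Then (10) and (17) give $\log Z(t)\le C(1+\tau)$. Cauchy–Schwarz and (18) give the same bound for $\log\mathbb Ee^{\lambda X_t/2}$. This proves (2), after decreasing $\lambda_0$.

**Step 4: the sharp constant.** Suppose $\kappa\neq0$. For an integer $k\ge1$, choose
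$$\ell=\lceil k\lambda^{-2}\rceil,\qquad n=k^2,\qquad R=n\ell\le2k^3\lambda^{-2}.$$
By (11), (16) and (17),
$$\log Z(t)\le\tfrac16(\kappa\lambda^3)_+t+C\big(k^3+\tau/k+|\lambda|\tau\big).$$
Apply this with $(1+1/k)\lambda$ in place of $\lambda$. Then use Hölder's inequality with exponents $1+1/k$ and $k+1$, together with (18) at $\theta=(k+1)\lambda$. There is a constant $c_0>0$ such that, whenever $k|\lambda|\le c_0$,
$$\log\mathbb Ee^{\lambda X_t}\le\tfrac16(\kappa\lambda^3)_+t+C\big(k^4+\tau/k+|\lambda|\tau\big).$$
Take $\lambda_0\le c_0$ and $k=\min\{\lceil\tau^{1/5}\rceil,\lfloor c_0/|\lambda|\rfloor\}$. This gives the upper bound in (3). Corollary 5 gives the lower bound.

Finally, let $N\to\infty$. The heights converge almost surely by §2.3, and (2) at $\pm2\lambda$ gives uniform integrability. After halving $\lambda_0$, both estimates hold on $\mathbb Z$. ∎

## 5. Moments and tails of the current

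For large $t$, (2) with $\lambda=\pm t^{-1/3}$ gives $\mathbb E\exp(|X_t|/t^{1/3})\le C$. This proves the upper bounds for $X_t$ in Theorem 2.

Now let $\kappa\ne0$. In terms of $\xi_t$, estimate (3) reads
$$\Big|\log\mathbb Ee^{u\xi_t}-\tfrac13u_+^3\Big|\le C\big(1+|u|^{12/5}+u^4t^{-1/3}\big),\qquad|u|\le ct^{1/3}.\tag{19}$$
Fix $u$ large. For all large $t$ we then have $\mathbb Ee^{u\xi_t}\ge4$ and $\mathbb Ee^{2u\xi_t}\le C$. The Paley–Zygmund inequality gives $\mathbb P(\xi_t\ge u^{-1}\log2)\ge c$. This proves the lower bounds for $X_t$ in Theorem 2.

*Proof of Theorem 3.* Take any sequence with $s\to\infty$ and $s/t^{2/3}\to0$. By (19), for every $\alpha\in\mathbb R$,
$$s^{-3/2}\log\mathbb Ee^{\alpha\sqrt s\,\xi_t}\longrightarrow\alpha_+^3/3 .$$
The limit is finite and differentiable on $\mathbb R$. By the Gärtner–Ellis theorem, $\xi_t/s$ satisfies a large deviation principle with speed $s^{3/2}$. The rate function is the Legendre transform of the limit, which equals $\frac23x^{3/2}$ for $x\ge0$. This gives the first assertion.

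For the second, take $u=-\delta s^{5/7}$ with $\delta>0$ small. When $1\le s\le t^{7/24}$, estimate (19) applies and $u^4t^{-1/3}\le|u|^{12/5}$. Markov's inequality gives
$$\mathbb P(\xi_t<-s)\le C\exp\big(-(\delta-C\delta^{12/5})s^{12/7}\big).\qquad∎$$

## 6. The second class particle

### 6.1 Upper bound

Return to the finite stationary system and fix $t\ge1$. By (R),
$$G_s(\eta):=\mathbb E[h_{-N}(s)\mid\eta(s)=\eta]=h_{-N}-\mathbb E_h^*\,h^*_0(s).$$
At an admissible site $y$, let $u_y(s,\eta)=D_yG_s(\eta)$. This is the probability that a second class particle, added at $y$ in the starred process, is at a position $\le0$ at time $s$. A particle that has left the system is counted on the side where it left.

By (M), $u_y\in[0,1]$ and $u_y$ is nonincreasing in $y$. Extend it to all sites with these properties. Put
$$P_N(R)=\sup_{s\le t}\,\langle u_{\lfloor Vs\rfloor+R}(s,\cdot)\rangle,\qquad P(R)=\limsup_{N\to\infty}P_N(R).$$

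**Lemma 9.** For $\delta\in(0,1)$ and $m\ge1$ there is $C$ such that, for all $t\ge1$ and all integers $R\ge1$,
$$P(3R)\le CtR^{-3/2}P(R)^{1-\delta}+CR^{-m}.$$

*Proof.* Take $\Psi$ and $z=\lfloor Vs\rfloor$ as in §4, and let $\varphi_y=\Psi_{y-R}-\Psi_{y-2R}$. This tent function is nonnegative, has sum $R$, and is supported in $(z+R,z+3R]$. Set
$$\Xi_s=\sum_y\varphi_y(s)(\eta_y(s)-\rho),\qquad\Gamma(s)=\mathbb E[h_{-N}(s)\,\Xi_s].$$
By independence, $\Gamma(0)=0$.

The Stein kernel of $\eta_0-\rho$ is $\sigma$, and $\langle\sigma\rangle=\chi$. So Lemma 6 gives
$$\Gamma(s)=\Big\langle\sum_y\varphi_y\,\sigma(\eta_y)\,u_y\Big\rangle\ge\Big\langle u_{z+3R}\sum_y\varphi_y\,\sigma(\eta_y)\Big\rangle .$$
Since $\sigma$ has all moments, the last sum is at least $\chi R/2$ outside an event of probability $CR^{-m}$. Hence
$$\Gamma(s)\ge\tfrac12\chi R\,\big(\langle u_{z+3R}\rangle-CR^{-m}\big).\tag{20}$$

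Next we differentiate $\Gamma$. The processes $h_{-N}$ and $\Xi$ have no common jumps. The drift of $h_{-N}$ is a function of $\eta_{-N+1}(s)$, which is independent of the centred variable $\Xi_s$. Therefore $\Gamma'(s)$ is the $\nu$-expectation of $G_s$ times the drift of $\Xi_s$.

That drift is the difference of the translates of (15) by $R$ and by $2R$, so the constants $v(0)$ cancel. Apply (7) to the sums of $w$, and Lemma 6 to the remaining currents. This expresses $\Gamma'(s)$ as the sum of:

- two terms $\pm R^{-1}\langle\sum_{y\in K}u_yW_y\rangle$, with $K=K_s+R$ and $K=K_s+2R$;
- boundedly many terms of size at most $R^{-1}\langle u_y|g|\rangle$, where $y\ge z+R$ and $g$ is a translate of one of finitely many local functions.

Since $u$ is nonnegative and nonincreasing, Abel summation gives $|\sum_Ku_yW_y|\le u_{z+R}M_K(W)$. Hölder's inequality, (6) and $0\le u\le1$ now give
$$|\Gamma'(s)|\le CR^{-1/2}P_N(R)^{1-\delta}.$$
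Integrate in $s$, compare with (20), and let $N\to\infty$. ∎

We claim that for every integer $m\ge0$,
$$P(R)\le C_m\,(t^{2/3}/R)^m\qquad(t\ge1,\ R\ge1).\tag{21}$$
The case $m=0$ is trivial. Assume (21) for $m$, and suppose $\zeta=t^{2/3}/R\le1$. Lemma 9 with $\delta=1/(2m+2)$ gives
$$P(3R)\le C\zeta^{3/2+m(1-\delta)}+CR^{-m-1}\le C\zeta^{m+1}.$$
Since $P$ is nonincreasing and at most one, (21) follows for $m+1$.

On $\mathbb Z$, the starred process is the mirror image of the original process. By §2.3 and translation invariance,
$$\lim_{N\to\infty}\chi^{-1}\langle\sigma(\eta_y)\,u_y(t,\cdot)\rangle=\mathbb P(y+Q^*(t)\le0)=\mathbb P(Q(t)\ge y).$$
Cauchy–Schwarz gives $\mathbb P(Q(t)\ge\lfloor Vt\rfloor+R)\le CP(R)^{1/2}$. The same argument for the mirror-image model bounds the other tail. Since (21) holds for every $m$, we obtain
$$\mathbb E|Q(t)-Vt|^m\le Ct^{2m/3}\qquad(m>0,\ t\ge1).\tag{22}$$

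### 6.2 Lower bound

We use two identities of Balázs and Seppäläinen [6]:
$$\operatorname{Cov}(\eta_y(t),\eta_0(0))=\chi\,\mathbb P(Q(t)=y),\qquad\operatorname{Var}h_x(t)=\chi\,\mathbb E|Q(t)-x|.\tag{23}$$
Here is a proof under our assumptions. The first identity is Lemma 6 with $g=\eta_0$ and $F(\eta)=\mathbb E[\eta_y(t)\mid\eta(0)=\eta]$.

For the second, let $H_i=h_{x+i}(t)-h_i(0)$. This sequence is square integrable by Theorem 1. It is a translation-covariant function of i.i.d. inputs, so $\operatorname{Cov}(H_0,H_n)\to0$. We have
$$H_0-H_n=\sum_{i=1}^n\big(\eta_{x+i}(t)-\eta_i(0)\big).$$
The first identity therefore gives
$$\operatorname{Var}(H_0-H_n)=2\chi\,\mathbb E\min\{n,|Q(t)-x|\}.$$
Letting $n\to\infty$ proves the second identity.

If $\kappa\ne0$, then §5 and (23) give $\mathbb E|Q(t)-Vt|\ge ct^{2/3}$ for large $t$. By (22) with $m=2$ and the Paley–Zygmund inequality,
$$\mathbb P\big(|Q(t)-Vt|\ge c't^{2/3}\big)\ge c'.$$
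This gives the lower bound for every $m>0$. Finally, (23) shows that $D(t)=t^{-1}\mathbb E(Q(t)-Vt)^2$. This completes the proof of Theorem 2. ∎
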